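# Fitting mixtures of $t$ and skew-$t$ distributions in polynomial time

Claude

*Autonomous unpublished manuscript*

**Abstract**

Mixtures of multivariate $t$ and skew-$t$ distributions are standard tools for clustering heavy-tailed data, but the EM-type algorithms used to fit them carry no global guarantee. For normal mixtures with $g$ components in $p$ dimensions, the known general algorithms have an exponent of $p$ that grows with $g$, and statistical query lower bounds indicate that this is unavoidable. This paper shows that heavy tails remove the obstacle. Every mixture of $g$ multivariate $t$ distributions with degrees of freedom in a fixed range can be estimated to total variation error $\varepsilon$ in time $fp^{c}$, where $c$ is an absolute constant and $f$ does not depend on $p$. No separation, moment or conditioning assumption is needed, and a dimension-free fraction of outliers is allowed. For skew-$t$ mixtures the time is $fp^{cs}$, where $s$ is the largest number of skewed components with nearly the same location. A statistical query lower bound shows that an exponent of order $s$ is necessary in that model of computation.

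## 1 Introduction

Mixtures of $t$ distributions were introduced into model-based clustering to protect it from outliers (Peel and McLachlan, 2000). They were later extended to asymmetric clusters (Pyne et al., 2009; Lee and McLachlan, 2013) and to factor-analytic forms for data with many variables (McLachlan et al., 2007). Lin et al. (2013) proposed the skew-$t$ factor analysis (STFA) model and named its finite mixtures as a next step. These models are fitted by EM-type iterations, whose outcome depends on the starting value. A basic question is whether any algorithm can fit them reliably in time polynomial in the number $p$ of variables.

Much is known for normal mixtures. Moitra and Valiant (2010) and Belkin and Sinha (2010) gave algorithms that are polynomial for a fixed number $g$ of components, and Bakshi et al. (2022) obtained a robust algorithm with cost $p^{O(g)}$. Diakonikolas et al. (2017b) showed that every statistical query algorithm has cost $p^{\Omega(g)}$. Their examples are "parallel pancakes": normal components stacked along a hidden direction, so that many moments agree with those of a single normal. Anderson et al. (2024) removed the dependence of the exponent on $g$ for clustering normal components that are well separated and all have mean zero. Theirs is the closest result to ours.

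Less is known for heavy tails. Dasgupta et al. (2005) and Chaudhuri and Rao (2008) treat separated components with independent coordinates. Kalavasis et al. (2026) treat translates of one distribution whose characteristic function decays polynomially, which excludes the $t$ distribution. Novikov (2025) treats a single elliptical distribution. We know of no published polynomial-time guarantee for $t$ mixtures with unrestricted scale matrices.

One might expect $t$ mixtures to be at least as hard as normal mixtures. We show that they avoid the normal barrier: the exponent of $p$ is an absolute constant, whatever the number of components. The reason is that in high dimensions the latent scale of each observation can be recovered. After a change of variables, a projection of the $h$th component given a scale $r$ is $N(\beta_hr,1+e_h)$. Its fourth Hermite moment is

$$\beta_h^4r^4+6\beta_h^2e_hr^2+3e_h^2 .$$

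A normal mixture offers only one value of $r$, and there these terms can cancel across components. A $t$ mixture offers every $r>0$, and for large $r$ each term is positive unless $\beta_h=e_h=0$. Skewness costs nothing further unless several skewed components share a location, and we determine the cost in that case too.

Several ideas are borrowed. The embedding $y\mapsto(1,y)$ is that of Kent and Tyler (1991), and the normalization is that of Tyler (1987) and Forster (2002). The filter in Section 4.1 adapts that of Diakonikolas et al. (2023a). The recursion, which either splits the mixture or lists candidate parameters, follows Bakshi et al. (2022). The positivity of the fourth Hermite moment of a centered normal mixture was exploited by Anderson et al. (2024). The use of the latent scale, and the resulting dimension reduction in Proposition 5, are the new ingredients.

Section 2 collects notation and preliminary facts, and Section 3 states the results. Section 4 develops the algorithm and Section 5 proves the lower bound. Section 6 discusses limitations. The longer derivations are in the Appendices.

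## 2 Preliminaries

We write $|\cdot|$ for the Euclidean (Frobenius) norm of a vector, matrix or tensor, $\langle\cdot,\cdot\rangle$ for the corresponding bilinear form, $\|\cdot\|$ for the spectral norm, and $d_{TV}$ for total variation distance. The standard normal density and distribution function are $\phi$ and $\Phi$. We put $D=p+1$ and $y^*=(1,y^{\mathrm T})^{\mathrm T}$. All degrees of freedom (df) lie in $[1/K,K]$ for a fixed $K\ge1$.

Cost means the number of observations and operations. Real arithmetic, eigendecomposition, evaluation of standard special functions and sampling of normal and gamma variables are taken as exact.

### 2.1 The restricted skew-$t$ distribution

Let $\xi\sim\chi_\nu$, $Z_0\sim N(0,1)$ and $Z\sim N_p(0,I)$ be independent. For $\Sigma\succ0$, the distribution $rSt_p(\mu,\Sigma,\lambda,\nu)$ is the law of

$$Y=\mu+\nu^{1/2}\xi^{-1}\big(\lambda|Z_0|+\Sigma^{1/2}Z\big).\tag{1}$$

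This is the family of Azzalini and Capitanio (2003), in the parameterization used by Lin et al. (2013). It is closed under invertible affine maps. Put $\Omega=\Sigma+\lambda\lambda^{\mathrm T}$, and call the distribution *skewed* if $\lambda\ne0$. For such a law $P=P^+$, let $P^-$ be the law with $\lambda$ replaced by $-\lambda$. Then

$$\tfrac12(P^++P^-)=t_p(\mu,\Omega,\nu).\tag{2}$$

Put $\zeta=(\xi,|Z_0|,Z^{\mathrm T})^{\mathrm T}$. Then (1) becomes

$$Y^*=\xi^{-1}M^0\zeta,\qquad M^0=\begin{bmatrix}1&0&0\\ \mu&\nu^{1/2}\lambda&\nu^{1/2}\Sigma^{1/2}\end{bmatrix}.\tag{3}$$

**Proposition 1.** *The variable $|\zeta|^2$ has the $\chi^2_{D+\nu}$ distribution and is independent of $\zeta/|\zeta|$. For symmetric $A$, unit $v$ and $x>0$,*

$$E(\zeta^{\mathrm T}A\zeta-\operatorname{tr}A)^8\le C|A|^8,\qquad \Pr(|v^{\mathrm T}\zeta|\le x)\le Cx^{1/K},$$

*where $C$ depends only on $K$. In particular, $E(v^{\mathrm T}\zeta)^2$ is bounded in terms of $K$.*

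**Proof:** See Appendix A.

### 2.2 A parameterization with observed scale

Let $\vartheta=(a,\nu,b,E,\delta)$, where $a>0$, $E$ is symmetric and $\delta\delta^{\mathrm T}\prec I+E$. Let $\mathcal L(\vartheta)$ be the law of $(R,X)$, where

$$R=a\xi,\qquad X=bR+\delta|Z_0|+(I+E-\delta\delta^{\mathrm T})^{1/2}Z.\tag{4}$$

Then $X/R$ is skew-$t$ with location $b$, $\Omega=(I+E)/(a^2\nu)$ and $\lambda=\delta/(a\nu^{1/2})$. Let $d(\vartheta,\vartheta')$ be the sum of the Euclidean distances between the five entries. Let $\vartheta^-$ be $\vartheta$ with $\delta$ replaced by $-\delta$.

**Proposition 2.** *On the set where $C_0^{-1}\le a\le C_0$, $|b|\le C_0$, $|E|\le C_0$ and $I+E\succeq C_0^{-1}I$, the map $\vartheta\mapsto\mathcal L(\vartheta)$ is uniformly continuous from $d$ to $d_{TV}$. Its modulus of continuity depends only on $C_0$ and $K$.*

**Proof:** See Appendix A.

### 2.3 Three algorithmic results

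**(R1)** (Diakonikolas et al., 2023c, main theorem.) Let $n$ nonzero vectors $z_j\in\mathbb R^D$ and $\epsilon>0$ be given. A randomized algorithm with cost polynomial in $nD/\epsilon$ finds, with high probability, one of two objects. The first is an invertible $G$ for which the vectors $U_j=D^{1/2}Gz_j/|Gz_j|$ satisfy $\|n^{-1}\sum_jU_jU_j^{\mathrm T}-I\|\le\epsilon$. The second is a proper subspace $W$ containing more than $n\dim(W)/D$ of the vectors.

**(R2)** (Diakonikolas et al., 2017a, Theorem 3.2.) Suppose that a law on $\mathbb R^m$ has covariance matrix at most $CI$, and that $\eta$ is small. From observations of any law within total variation $\eta$ of it, its mean can be estimated with Euclidean error $O\{(C\eta)^{1/2}\}$, with probability $0.9$, at cost polynomial in $m/\eta$.

**(R3)** (Devroye and Lugosi, 2001, Chapter 6.) Suppose that $L$ densities can be evaluated and sampled. The Scheffé tournament uses $O(\epsilon^{-2}\log L)$ observations from a law $Q$. With probability $0.99$ it selects a density whose distance from $Q$ is at most nine times the smallest such distance, plus $\epsilon$.

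The failure probabilities in (R1) and (R2) can be reduced by repetition.

## 3 The skew-$t$ mixture model

We consider

$$P=\sum_h\pi_hP_h,\qquad P_h=rSt_p(\mu_h,\Sigma_h,\lambda_h,\nu_h),$$

with all parameters unknown. Call components $h$ and $l$ *$\sigma$-close* if

$$(\mu_h-\mu_l)^{\mathrm T}\Omega^{-1}(\mu_h-\mu_l)<\sigma^2\quad\text{for both }\Omega=\Omega_h\text{ and }\Omega=\Omega_l .$$

Let $\mathcal M_p(g,s,\sigma,K)$ consist of the mixtures with at most $g$ components and df in $[1/K,K]$, in which each skewed component is $\sigma$-close to at most $s$ skewed components, itself included. Taking $s=g$ imposes no condition on the locations. The marginal law of an STFA model has the form (1), so mixtures of STFA models are included, with any numbers of factors.

**Theorem 1.** *There is an absolute constant $c$ with the following property. For all $g,s,K\ge1$ and $\sigma,\varepsilon\in(0,1)$ there are $\eta>0$, $f<\infty$ and a randomized algorithm, none of which depends on $p$, such that the following holds for every $p$. Let $P\in\mathcal M_p(g,s,\sigma,K)$, and let $Q$ be any law with $d_{TV}(Q,P)\le\eta$. From independent observations of $Q$, at cost at most $fp^{cs}$, the algorithm returns a skew-$t$ mixture $\hat P$ with at most $g$ components. With probability at least $0.9$, $d_{TV}(\hat P,P)\le\varepsilon$.*

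A mixture of symmetric components satisfies the condition with $s=1$.

**Corollary 1.** *Every mixture of $g$ multivariate $t$ distributions with df in $[1/K,K]$ can be estimated to total variation error $\varepsilon$ at cost $f(g,K,\varepsilon)\,p^c$. The weights, locations and scale matrices are arbitrary, and the df may differ between components.*

The dependence on $s$ is not an artifact. A *statistical query algorithm* sees the law of $Y$ only by asking for expectations $E\psi(Y)$ with $|\psi|\le1$, which are answered up to a stated tolerance. Answering a query of tolerance $\tau$ by averaging takes about $\tau^{-2}$ observations.

**Theorem 2.** *For $s\ge1$ and $\nu>0$ there is $\varepsilon_s>0$ such that the following holds for all large $p$. Suppose that a statistical query algorithm estimates, to error $\varepsilon_s$ with probability $0.9$, every mixture of at most $s$ skew-$t$ distributions with $\mu_h=0$, $\Omega_h=I$ and $\nu_h=\nu$. Then it makes more than $\exp(p^{1/2}/6)$ queries, or a query of tolerance below $2p^{-(2s-1)/8}$.*

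## 4 Estimation of the mixture

Fix $g,s,\sigma,K$. A quantity is *bounded* if it has a bound that may depend on these and on accuracy parameters, but not on $p$ or on the mixture. The same convention applies to $O(\cdot)$. The letter $c$ in an exponent denotes an absolute constant.

A *test* is a possibly randomized map from $\mathbb R^p$ to $\{0,1\}$ that costs $O(p^2)$ to evaluate. It is a *$\rho$-split* of $P$ if the components form two nonempty groups with the following property. The test equals 1 with probability at least $1-\rho$ under each component of the first group, and with probability at most $\rho$ under each component of the second.

### 4.1 Rescaling

For an invertible $D\times D$ matrix $G$, let $M_h$ be the positive multiple of $GM_h^0$ for which $S_h=M_hM_h^{\mathrm T}$ has trace $D$. Put

$$U=D^{1/2}GY^*/|GY^*|.$$

By (3), $U=D^{1/2}M_h\zeta/|M_h\zeta|$ under $P_h$.

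**Proposition 3.** *Given $w,\rho\in(0,1)$, there are positive constants $C_1,c_1,\eta_1$ and a procedure of cost $O(p^c)$ with the following property. Suppose that $p$ is large, every $\pi_h\ge w$, and $d_{TV}(Q,P)\le\eta_1$. With probability at least $0.9$, the procedure returns either $2g+1$ tests, one of which is a $\rho$-split, or a matrix $G$ such that*

$$\max_h|S_h-I|\le C_1,\qquad \max_h\,t^{\mathrm T}S_ht\ge c_1\quad\text{for every unit }t.\tag{5}$$

**Proof:** See Appendix B.

### 4.2 Recovery of the scale

Suppose that (5) holds. Multiplying $G$ on the left by an orthogonal matrix preserves (5), so we may take its first row to be a positive multiple of $(1,0,\dots,0)$. Then $M_h\zeta$ has law $\mathcal L(\vartheta_h)$ for some $\vartheta_h$, and

$$S_h=S(\vartheta_h)=\begin{bmatrix}a_h^2&a_h^2b_h^{\mathrm T}\\ a_h^2b_h&a_h^2b_hb_h^{\mathrm T}+I+E_h\end{bmatrix}.\tag{6}$$

For each observation draw an independent $\chi\sim\chi_D$, and define

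$$(R,X^{\mathrm T})^{\mathrm T}=\chi D^{-1/2}U.$$

The ratio $X/R$ is a known invertible affine function of $Y$.

**Proposition 4.** *Assume (5).*

*(i) Under $P_h$, the law of $(R,X)$ is within $O(p^{-1/2})$ of $\mathcal L(\vartheta_h)$ in total variation.*

*(ii) There is $\tau>0$, depending only on $g,K,\rho,c_1$, such that for large $p$ the following holds. To each unit $t\in\mathbb R^D$ one can attach $g$ explicit tests so that, if $t^{\mathrm T}S_ht\le3\tau^2$ for some $h$, then one of them is a $\rho$-split.*

**Proof:** See Appendix C.

### 4.3 Dimension reduction

Call $P^*=\sum_h\pi_h\mathcal L(\vartheta_h)$ *$\theta$-regular* if the following holds for each $h$ with $\delta_h\neq0$. At most $s-1$ other indices $l$ have $\delta_l\ne0$ and $|b_l-b_h|<\theta$. Each such $l$ satisfies $d(\vartheta_l,\vartheta_h)\ge\theta$ and $d(\vartheta_l,\vartheta_h^-)\ge\theta$.

**Proposition 5.** *Given $w,C_2,\gamma,\theta>0$, there are $\eta_2>0$ and a procedure of cost $O(p^{cs})$ with the following property. Let $P^*$ have at most $g$ components, with*

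$$\pi_h\ge w,\qquad C_2^{-1}\le a_h\le C_2,\qquad |b_h|\le C_2,\qquad |E_h|\le C_2.$$

*From observations of any law within $\eta_2$ of $P^*$, the procedure returns a subspace $V$ of $\mathbb R^p$ and a subspace $\mathcal W$ of symmetric matrices, both of bounded dimension. With probability at least $0.9$, every $b_h$ is within $\gamma$ of $V$, every $E_h$ is within $\gamma$ of $\mathcal W$, and, if $P^*$ is $\theta$-regular, every $\delta_h$ is within $\gamma$ of $V$.*

**Proof:** See Appendix D.

### 4.4 The algorithm and the proof of Theorem 1

The *size* of a mixture is its number of components plus its number of skewed components. We prove the following statement by induction on $n\le2g$.

**(L$_n$)** For each $\varepsilon\in(0,1)$ there are $\eta(n,\varepsilon)>0$ and a procedure of cost $O(p^{cs})$ that returns a list of bounded length. If $P\in\mathcal M_p(g,s,\sigma,K)$ has size at most $n$ and $d_{TV}(Q,P)\le\eta(n,\varepsilon)$, then with probability $0.99$ the list contains a skew-$t$ mixture that is within $\varepsilon$ of $P$ and has no more components than $P$.

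Theorem 1 follows from (L$_{2g}$) with accuracy $\varepsilon/40$ and $\eta\le\varepsilon/40$. Discard the members of the list with more than $g$ components, and apply (R3) with $\epsilon=\varepsilon/4$.

Statement (L$_0$) is vacuous. Assume (L$_{n-1}$). Since lists from repeated runs can be united, a success probability bounded away from zero is enough. Put

$$\eta'=\min\{\eta(n-1,\varepsilon/4),\varepsilon/4\},\qquad w=\eta'/2,\qquad\rho=w\eta'/2.$$

Take $C_1,c_1,\eta_1,\tau$ from Propositions 3 and 4. If (5) holds and every $a_h\ge\tau$, then (6) shows that the bounds of Proposition 5 hold with a constant $C_2$. Small constants $\theta$ and $\gamma$ are specified below, and they determine $\eta_2$.

We require $\eta\le\min(w\eta'/4,\eta_1,\eta_2/2)$. Choose $p_0$ so that, for $p\ge p_0$, Propositions 3 and 4 apply and the error in Proposition 4(i) is at most $\eta_2/2$.

For $p\ge p_0$ the procedure is as follows. Each step uses fresh observations, and it is abandoned if it exceeds the cost or dimension bounds that hold under its hypotheses.

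**Step 1:** Run the procedure of (L$_{n-1}$), with accuracy $\varepsilon/4$, and keep its list.

**Step 2:** Run the procedure of Proposition 3. If it returns tests, keep them and go to Step 5.

**Step 3:** Apply Proposition 5 to $(R,X)$. Form candidates $\vartheta$ from $\gamma$-nets of the bounded ranges of $a$, $\nu$, $b\in V$, $E\in\mathcal W$ and $\delta\in V$. Multiply each candidate $\delta$ by $1-\gamma^{1/2}$. List all mixtures of at most $g$ admissible candidates, with weights on a fine grid, transformed back to laws of $Y$.

**Step 4:** Keep the tests of Proposition 4(ii) for $t=(1,0,\dots,0)^{\mathrm T}$. For each candidate $\vartheta$, also keep those for a unit eigenvector of $S(\vartheta)$ with smallest eigenvalue.

**Step 5:** For each test kept, run the procedure of (L$_{n-1}$), with accuracy $\varepsilon/4$, on the observations with outcome 1 and on those with outcome 0. List all mixtures of one member of each resulting list, with weights on a fine grid.

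We check correctness in four cases.

*Case 1: some $\pi_h<w$.* Deleting that component and renormalizing gives a mixture in the class, of smaller size, within $\eta'/2$ of $P$. Thus Step 1 succeeds.

*Case 2: two distinct $\sigma$-close skewed components satisfy $d_{TV}(P_l,P_h^\pm)\le w$ for one of the signs.* Replace $P_l$ by $P_h^\pm$, which moves $P$ by at most $\eta'/2$. By (2), the pair can then be rewritten with at most two components, of which at most one is skewed, and that one has parameters $\mu_h,\Omega_h$. The new mixture is in the class and has smaller size. Again Step 1 succeeds.

From now on assume that neither case holds.

*Case 3: one of the tests kept is a $\rho$-split.* The subprobability law of the observations with a given outcome is within $2\eta+\rho$, in $L^1$, of the sum of $\pi_hP_h$ over the corresponding group. Each outcome therefore has probability at least $w/2$. The conditional law is within $(2\eta+\rho)/w\le\eta'$ of the normalized submixture. Both submixtures are in the class and have smaller size, so Step 5 succeeds.

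Case 3 occurs if Step 2 returns tests. It occurs if some $a_h<\tau$, by the first choice of $t$ in Step 4. It also occurs if every $a_h\ge\tau$ but some $S_h$ has an eigenvalue below $\tau^2$. Indeed, for small $\gamma$ some candidate satisfies $\|S(\vartheta)-S_h\|\le\tau^2$, and its eigenvector in Step 4 has $t^{\mathrm T}S_ht\le3\tau^2$.

*Case 4: every $S_h\succeq\tau^2I$.* Then $a_h\ge\tau$, and the Schur complement $I+E_h$ in (6) is at least $\tau^2I$. The scale matrices $(I+E_h)/(a_h^2\nu_h)$ of $X/R$ are thus bounded below. Since $\sigma$-closeness is affine invariant, $|b_h-b_l|<\theta$ implies $\sigma$-closeness when $\theta$ is small.

Because Case 2 fails, Proposition 2 shows that distinct $\sigma$-close skewed components have $d(\vartheta_l,\vartheta_h)\ge\theta$ and $d(\vartheta_l,\vartheta_h^-)\ge\theta$ when $\theta$ is small. Fix such a $\theta$. Then $P^*$ is $\theta$-regular, so each $\vartheta_h$ is within $O(\gamma)$ of a point of the net.

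This point has $\delta^{\mathrm T}(I+E)^{-1}\delta\le1+O(\gamma)$, so it is admissible after $\delta$ is multiplied by $1-\gamma^{1/2}$. By Proposition 2, Step 3 succeeds when $\gamma$ is small.

It remains to treat $p<p_0$. Run Step 1, so that we may assume every $\pi_h\ge w$. Take a bounded number $N$ of observations, enough for each component to supply $p+1$ of them with probability $0.99$. Require also $\eta\le0.01/N$, so that the sample can be coupled to a sample from $P$ with probability $0.99$. This last requirement does not affect $p_0$.

Standardize a component to have $\mu=0$ and $\Omega=I$. By (2), its density is at most $2t_p(\cdot\,;0,I,\nu)$. Hence the matrix with columns $Y_1^*,\dots,Y_{p+1}^*$ drawn from it, and the inverse of that matrix, are uniformly bounded in probability. In the affine coordinates that send these observations to the origin and the coordinate vectors, $|\mu|$, $\|\Omega\|$ and $\|\Omega^{-1}\|$ are therefore bounded with probability $1-0.01/g$. By Proposition 2, such laws have a finite $\varepsilon/2$-net. List all mixtures of at most $g$ laws obtained from the $(p+1)$-subsets of the sample and the members of this net, with weights on a grid.

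Finally, the recursion has depth at most $2g$ and a bounded number of branches. Supplying an observation to a recursive call takes a bounded expected number of draws and test evaluations. The costs of the levels therefore add, up to bounded factors, and the exponent $c$ does not grow with the depth. This proves (L$_n$) and Theorem 1. ∎

**Remark 1.** When $s=1$, Case 2 cannot occur, and every other case approximates the components one at a time. The list then contains a mixture whose joint law of label and observation is within $\varepsilon$ of the true one. By (R3), a number of labelled observations from $P$ that does not depend on $p$ suffices to select a classifier whose error exceeds the Bayes error by at most a universal multiple of $\varepsilon$.

**Remark 2.** The upper bound on the df matters. For fixed $p$, a $t$ law tends to a normal law in total variation as $\nu\to\infty$. Without that bound, the lower bound of Diakonikolas et al. (2017b) would apply.

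## 5 Proof of the lower bound

We use the hidden-direction method of Diakonikolas et al. (2017b). A related construction for mixtures of linear classifiers appears in Diakonikolas et al. (2023b).

Choose distinct $d_1,\dots,d_s\in(0,1)$ and a nonzero solution of

$$\sum_hc_hd_h^{2k-1}=0\qquad(k=1,\dots,s-1),$$

scaled so that $\sum_h|c_h|=1$. By the Vandermonde determinant, $\sum_hc_hd_h^{2s-1}\ne0$. Put $\pi_h=|c_h|$ and $\delta_h=\operatorname{sign}(c_h)d_h$. For unit $v$ define

$$P_v=\sum_h\pi_h\,rSt_p(0,I-\delta_h^2vv^{\mathrm T},\delta_hv,\nu),\qquad P_0=t_p(0,I,\nu).$$

Under $P_v$ we have $Y=\nu^{1/2}X/\xi$, where $X$ is independent of $\xi$. The density of $X$ relative to $N_p(0,I)$ is $1+A(v^{\mathrm T}x)$, with

$$A(z)=\sum_h\pi_h\big[2\Phi\{\delta_hz/(1-\delta_h^2)^{1/2}\}-1\big],\qquad|A|\le1.$$

We have $E\exp(\beta v^{\mathrm T}X-\beta^2/2)=2\sum_h\pi_h\Phi(\beta\delta_h)$. Hence the Hermite expansion of $A$ starts exactly in degree $2s-1$, and

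$$|E\{A(v^{\mathrm T}Z)A(v'^{\mathrm T}Z)\}|\le|v^{\mathrm T}v'|^{2s-1}.\tag{7}$$

The densities of $v^{\mathrm T}Y$ under $P_v$ and $P_0$ differ by $E\{W^{1/2}(\phi A)(W^{1/2}y)\}$, where $W=\xi^2/\nu$. The derivatives of this function at zero are those of $\phi A$ multiplied by positive moments of $W$, so they do not all vanish. Thus $d_{TV}(P_v,P_0)\ge3\varepsilon_s$ for some $\varepsilon_s>0$ independent of $p$ and $v$.

Random selection gives $L=\lfloor\exp(p^{1/2}/5)\rfloor$ unit vectors with pairwise inner products at most $p^{-1/4}$ in absolute value. Put $\tau=2p^{-(2s-1)/8}$. Averaging over $\xi$ turns a query about $Y$ into a query about $X$.

Suppose that a query has expectations under $P_v$ and $P_0$ that differ by more than $\tau$ for $n$ of these vectors. Apply the Cauchy–Schwarz inequality to the signed sum of the corresponding functions $A(v^{\mathrm T}Z)$. By (7), $n^2\tau^2\le n+n^2\tau^2/4$, so $n\le2/\tau^2$.

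Now answer each query with its expectation under $P_0$ whenever this is allowed. For large $p$, any $\exp(p^{1/2}/6)$ queries of tolerance at least $\tau$ are answered identically under $P_0$ and under at least half of the $P_v$. An algorithm that succeeds for $P_0$ with probability $0.9$ therefore fails for some $P_v$ with probability at least $0.4$. This proves Theorem 2. ∎

## 6 Conclusion

The dimension exponent needed to fit a $t$ mixture does not depend on the number of components. For skew-$t$ mixtures it is governed by the number of skewed components that share a location. The latent scale, usually introduced for robustness, also supplies the information that defeats moment matching.

The results have limits. The constants $f$ and $\eta$ come partly from a compactness argument, and we give no explicit bounds for them. The algorithm is not proposed as a practical replacement for EM. Its output has unrestricted scale matrices even when the true components are factor analyzers. As in the normal case, the lower bound concerns statistical query algorithms, while the upper bound uses the observations directly. It would be useful to find the true dependence on $g$ and $\varepsilon$, and to treat the unrestricted skew-$t$ family.

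## Appendix A: Proofs of Propositions 1 and 2

*Proposition 1.* The density of $\zeta$ is proportional to $\xi^{\nu-1}\exp(-|\zeta|^2/2)$ on a cone, which gives the first assertion.

Partition $\zeta$ into $\zeta'=(\xi,|Z_0|)^{\mathrm T}$ and $Z$. Then

$$\zeta^{\mathrm T}A\zeta-\operatorname{tr}A=(\zeta'^{\mathrm T}A_{11}\zeta'-\operatorname{tr}A_{11})+2\zeta'^{\mathrm T}A_{12}Z+(Z^{\mathrm T}A_{22}Z-\operatorname{tr}A_{22}).$$

Each term has $L^8$ norm at most $C|A|$, by the bounded moments of $\zeta'$ and the usual moment bounds for Gaussian linear and quadratic forms.

Finally, $v^{\mathrm T}\zeta$ is a sum of independent multiples of $\xi$, $|Z_0|$ and a standard normal variable. One of the coefficients is at least $3^{-1/2}$ in absolute value. Each of the three variables gives probability at most $Cx^{1/K}$ to any interval of length $x$. ∎

*Proposition 2.* Put $\Gamma=I+E$, $\beta=\Gamma^{-1}\delta$ and $k=(1-\delta^{\mathrm T}\beta)^{1/2}$. Let $N\sim N_p(0,\Gamma)$ be independent of $(R,Z_0)$. The variable $L=\beta^{\mathrm T}N+kZ_0$ is standard normal and has covariance $\delta$ with $N$. Hence $\mathcal L(\vartheta)$ is the law of $(R,bR+N)$ given $L>0$.

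Let $d(\vartheta,\vartheta')=\gamma\to0$. All limits below are uniform in $p$. The laws of $R$ and $R'$ approach each other in total variation. By Pinsker's inequality,

$$d_{TV}\{N_p(br,\Gamma),N_p(b'r,\Gamma')\}\le C\gamma(1+r).$$

We can therefore couple the two constructions, with the same $Z_0$, so that $(R,bR+N)=(R',b'R'+N')$ with probability $1-o(1)$. On this event,

$$L-L'=(\beta-\beta')^{\mathrm T}N-\beta'^{\mathrm T}(b-b')R+(k-k')Z_0.$$

The right side tends to zero in probability, because $|\beta-\beta'|+|k^2-k'^2|\le C\gamma$. The two conditioning events have probability $1/2$ and differ with probability $o(1)$. The result follows. ∎

## Appendix B: Proof of Proposition 3

**A tail bound.** Suppose that $\|S_h\|\le L$. For symmetric $A$ with $|A|=1$, and for $x\ge1$,

$$P_h\big(|U^{\mathrm T}AU-\langle A,S_h\rangle|\ge x\big)\le C_Lx^{-4}.\tag{B.1}$$

To see this, put $\alpha=\zeta^{\mathrm T}M_h^{\mathrm T}AM_h\zeta-\langle A,S_h\rangle$ and $\beta=|M_h\zeta|^2/D-1$. By Proposition 1, $\alpha$ and $D^{1/2}\beta$ have bounded eighth moments. The difference in (B.1) equals

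$$\frac{\alpha-\beta\langle A,S_h\rangle}{1+\beta},$$

and $|\langle A,S_h\rangle|\le LD^{1/2}$. Markov's inequality gives the bound on the event $\beta\ge-1/2$. The complementary event has probability $O(D^{-4})$, and the difference never exceeds $2D$. This proves (B.1).

**The sample.** Let $\eta=\eta_1\le w/100$, and take $n=\lceil CD^6/\eta^2\rceil$ observations. By coupling, with high probability they form a clean sample from $P$ in which at most $2\eta n$ points have been altered. Almost surely, any $D$ clean vectors $Y_j^*$ are linearly independent.

The sets $\{y:y^{*\mathrm T}Ay^*>0\}$ form a class of VC dimension at most $D^2$. Call an event *simple* if it states that $U^{\mathrm T}AU$ lies in an interval or in the complement of an interval, for some $G$ and $A$. By the Vapnik–Chervonenkis inequality, with high probability the clean frequency of every simple event is within $\eta/D^2$ of its probability under $P$. Assume these properties from now on.

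The procedure maintains a set $J$ of observations, initially all of them. Every deletion will remove at least as many altered points as unaltered ones, so at most $4\eta n$ points are ever deleted. Write $P_J$ and $E_J$ for frequencies and averages over $J$. For every simple event, $P_J$ is within $7\eta$ of $P$.

**One round** consists of the following four steps.

(a) Apply (R1) to the vectors $Y_j^*$, $j\in J$, with $\epsilon=1/D$. Repeated vectors can be made distinct by rescaling. If it returns a subspace $W$, then $W$ contains more than $2\dim W$ points, of which at most $\dim W$ are unaltered. Delete these points and start a new round. Otherwise we have $G$ with

$$\|E_JUU^{\mathrm T}-I\|\le1/D,\qquad\text{and hence}\qquad|E_JUU^{\mathrm T}-I|\le1.$$

Let $t$ be a top unit eigenvector of $S_h$. By Proposition 1 and Markov's inequality, there is $c'>0$ such that $(t^{\mathrm T}U)^2\ge c'\|S_h\|$ with $P_h$-probability at least $1/2$. This event has $P_J$-frequency at least $w/4$, while $E_J(t^{\mathrm T}U)^2\le2$. Thus $\|S_h\|\le L=8/(c'w)$, and (B.1) applies.

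Fix $x_0\ge1$ with $C_Lx_0^{-4}\le\min(\rho,w/16)$. For every $A$ with $|A|=1$ and every $h$,

$$P_J\big(|U^{\mathrm T}AU-\langle A,S_h\rangle|<x_0\big)\ge w/2.\tag{B.2}$$

(b) By an eigenvector computation, find a symmetric $A$ with $|A|=1$ that maximizes the variance over $J$ of $y=U^{\mathrm T}AU$. If this variance is at most the constant $\Lambda$ defined in (d), return $G$.

(c) Otherwise let $q_-$ and $q_+$ be the lower and upper $w/4$ quantiles of $y$ over $J$. Put $\ell=q_+-q_-$ and $\beta_h=\langle A,S_h\rangle$. By (B.2), every $\beta_h$ lies in $[q_--x_0,q_++x_0]$. By (B.1), $q_-\ge\min_h\beta_h-x_0$ and $q_+\le\max_h\beta_h+x_0$.

If $\ell\ge8gx_0$, two consecutive $\beta_h$ differ by at least $(\ell-2x_0)/g$. After $x_0$ is removed from each end of this gap, there remains a subinterval of $[q_-,q_+]$ of length at least $\ell/(2g)$. Hence one of the tests

$$1\{y>q_-+k\ell/(2g)\},\qquad k=0,\dots,2g,$$

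is a $\rho$-split. Return these tests.

(d) If $\ell<8gx_0$, every $\beta_h$ is within $(8g+1)x_0$ of $q_-$. By (B.1), there is a constant $C'$ with $P(|y-q_-|>x)\le C'x^{-4}$ for all $x\ge1$. Put $\Lambda=4C'+17$.

For some $x\ge1$, more than $2n(C'x^{-4}+D^{-2})$ points of $J$ satisfy $|y-q_-|>x$. Otherwise, since $|y-q_-|\le2D$ and $J$ has at least $n/2$ points,

$$E_J(y-q_-)^2\le1+\int_1^{2D}8x(C'x^{-4}+D^{-2})\,dx\le\Lambda,$$

and the procedure would have stopped at (b). At most $n(C'x^{-4}+D^{-2})$ of these points are unaltered. Find such an $x$ by sorting, delete the points, and start a new round.

There are at most $n$ rounds, so the cost is $O(p^c)$.

**Verification of (5).** Suppose that $G$ is returned. For every symmetric $A$ with $|A|=1$, the variable $U^{\mathrm T}AU$ has mean over $J$ within 1 of $\operatorname{tr}A$ and variance at most $\Lambda$. Chebyshev's inequality and (B.2) give

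$$|\langle A,S_h-I\rangle|\le1+x_0+(2\Lambda/w)^{1/2}=:C_1 .$$

This is the first part of (5).

For unit $t$, the variable $(t^{\mathrm T}U)^2$ has mean over $J$ at least $1/2$ and second moment at most $\Lambda+4$. By the Paley–Zygmund inequality, $P_J\{(t^{\mathrm T}U)^2\ge1/4\}\ge c''=1/(16\Lambda+64)$. The constant $\Lambda$ does not depend on $\eta$, so we may require $7\eta\le c''/2$. Then some component satisfies

$$c''/2\le P_h\{(t^{\mathrm T}U)^2\ge1/4\}\le\Pr(|M_h\zeta|^2\le D/2)+8E(t^{\mathrm T}M_h\zeta)^2\le O(D^{-4})+Ct^{\mathrm T}S_ht .$$

For large $p$ this gives the second part of (5). ∎

## Appendix C: Proof of Proposition 4

(i) Put $\bar\zeta=\zeta/|\zeta|$. The vector $U$ is a function of $\bar\zeta$, and

$$M_h\zeta=|\zeta|\,|M_h\bar\zeta|\,D^{-1/2}U.$$

Given $\bar\zeta$, we must therefore compare $\chi_D^2$ with $|M_h\bar\zeta|^2\chi^2_{D+\nu}$. Pinsker's inequality for gamma laws bounds their distance by

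$$CD^{1/2}\big||M_h\bar\zeta|^2-1\big|+CD^{-1/2}.$$

The matrix $M_h^{\mathrm T}M_h-I$ has trace $-1$ and squared norm $|S_h-I|^2+1$. By the independence and the moment bound in Proposition 1,

$$E\big||M_h\bar\zeta|^2-1\big|=\frac{E|\zeta^{\mathrm T}(M_h^{\mathrm T}M_h-I)\zeta|}{E|\zeta|^2}=O(D^{-1}).$$

This proves (i).

(ii) By Proposition 1, choose $H\ge2$ so that $H^{-1}<|v^{\mathrm T}\zeta|<H$ with probability at least $1-\rho/2$, for every unit $v$. Define $\tau$ by $3\tau^2=c_1H^{-4g}$. Put $z_k=c_1^{1/2}H^{-2k-1}$ for $k=0,\dots,g-1$. The tests are

$$1\{|(R,X^{\mathrm T})t|>z_k\}.$$

Among the numbers $(t^{\mathrm T}S_ht)^{1/2}$, one is at least $c_1^{1/2}$ and one is at most $c_1^{1/2}H^{-2g}$. The $g$ disjoint intervals $(z_k/H,z_kH)$ lie between these two values, so one interval contains none of the numbers. The corresponding test is a $\rho/2$-split for the laws $\mathcal L(\vartheta_h)$. By (i), it is a $\rho$-split of $P$ for large $p$. ∎

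## Appendix D: Proof of Proposition 5

### D.1 The statistics

Let $\kappa_h(r)\propto r^{\nu_h-1}\exp\{-r^2/(2a_h^2)\}$ be the density of $R$ in component $h$. For $z\in\mathbb C^p$, (4) shows that the density of $R$ at $r$, multiplied by $E\{\exp(z^{\mathrm T}X-z^{\mathrm T}z/2)\mid R=r\}$, is

$$\Psi(r,z)=2\sum_h\pi_h\kappa_h(r)\exp\big(rb_h^{\mathrm T}z+z^{\mathrm T}E_hz/2\big)\Phi(\delta_h^{\mathrm T}z).\tag{D.1}$$

Define the Hermite tensors by $\exp(z^{\mathrm T}x-z^{\mathrm T}z/2)=\sum_k\langle H_k(x),z^{\otimes k}\rangle/k!$. For $\omega\in\mathbb R$ and $v\in\mathbb R^p$, differentiation in $z$ gives

$$T_k(\omega,v):=E\big\{e^{i\omega R+iv^{\mathrm T}X+|v|^2/2}H_k(X-iv)\big\}=\int_0^\infty e^{i\omega r}\nabla_z^k\Psi(r,iv)\,dr.\tag{D.2}$$

For bounded $k$ and $|v|$, the random tensor in (D.2) has bounded second moment in every unit direction. To see this, note first that $|EH_k(X)|$ is bounded. Indeed, by (D.1), $EH_k(X)$ is a bounded sum of tensor products of the $b_h$, $\delta_h$ and $E_h$. For real symmetric $A$ of order $k$, the Hermite product formula is

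$$\langle A,H_k\rangle^2=\sum_{j=0}^kj!\binom kj^2\langle A\otimes_jA,H_{2k-2j}\rangle,$$

where the contraction over $j$ indices satisfies $|A\otimes_jA|\le|A|^2$. Thus $E\langle A,H_k(X)\rangle^2=O(|A|^2)$. Finally, $H_k(X-iv)$ is a binomial sum of symmetrized products of $H_j(X)$, $j\le k$, with powers of $-iv$.

It follows that $|T_k|$ is bounded. By (R2), any bounded number of these tensors, with $k\le4s$, can be estimated to any fixed Euclidean accuracy at cost $O(p^{cs})$, provided that $\eta_2$ is a sufficiently small constant.

### D.2 The subspace $V$

Fix an enumeration of the rationals that starts with 0. For an integer $m$, let $\mathcal F_m$ consist of its first $\lfloor m^{1/2}\rfloor$ terms. All estimates $\hat T$ below have error at most $1/m$.

Let $\operatorname{sp}(\hat T)$ be the span of the left singular vectors, with singular values at least $1/m$, of the $p\times p^{k-1}$ unfoldings of $\operatorname{Re}\hat T$ and $\operatorname{Im}\hat T$. Its dimension is at most $2m^2|\hat T|^2$. If $T[t]$ denotes contraction with $t$ in one index, then

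$$|T[t]|\le3/m\quad\text{for unit }t\perp\operatorname{sp}(\hat T).\tag{D.3}$$

Let $V_1$ be the sum of the spaces $\operatorname{sp}\{\hat T_4(\omega,0)\}$ over $\omega\in\mathcal F_m$. Let $\mathcal N$ be a $1/m$-net of the unit ball of $V_1$. Using fresh observations, put

$$V=V_1+\sum\operatorname{sp}\{\hat T_k(\omega,\omega'u)\},$$

where the sum is over $\omega,\omega'\in\mathcal F_m$, $u\in\mathcal N$ and $1\le k\le2s$. For fixed $m$, the number of statistics and the dimension of $V$ are bounded.

We claim that, as $m\to\infty$, the following hold uniformly in $p$, the mixture, the estimates, $h$ and the unit vector $t$:

(a) $b_h^{\mathrm T}t\to0$ and $t^{\mathrm T}E_ht\to0$ for $t\perp V_1$;

(b) $|E_ht|\to0$ for $t\perp V$;

(c) $\delta_h^{\mathrm T}t\to0$ for $t\perp V$, if $P^*$ is $\theta$-regular.

**Passage to a limit.** Take any sequence of instances with $m\to\infty$, together with vectors $t$, $u\in\mathcal N$ and, in (c), a third vector $y$. On the span of these vectors, $\Psi$ depends on the parameters only through finitely many scalars, such as $a_h$, $b_h^{\mathrm T}u$ and $t^{\mathrm T}E_hu$. These will be bounded.

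Pass to a subsequence on which they converge, and on which the number of components and the set of skewed components are constant. Write $b_h(u)$, $E_h(t,u)$ and so on for the limits, extended linearly. Let $\Psi_\infty$ be (D.1) with these limits. The limiting weights are at least $w$.

Let $\partial$ be a fixed iterated derivative in the directions $t$ and $y$. Suppose that

$$\int_0^\infty e^{i\omega r}\partial\Psi(r,i\omega'u)\,dr\to0$$

for all rational $\omega,\omega'$. Dominated convergence, continuity in $(\omega,\omega')$, uniqueness of Fourier transforms and analyticity in $\omega'$ then give

$$\partial\Psi_\infty(r,\alpha u)=0\qquad(r>0,\ \alpha\in\mathbb R).\tag{D.4}$$

The same argument applies with $u=0$.

We also use the following fact.

**(LI)** The functions $r^e\exp\{-r^2/(2a^2)+br\}$, for distinct real triples $(e,a,b)$ with $a>0$, are linearly independent on $(0,\infty)$.

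Indeed, of any two of them, one is negligible relative to the other as $r\to\infty$.

**Proof of (a).** By (D.3) and (D.4) with $u=0$,

$$\sum_h\pi_h\kappa_h(r)q_h(r)=0\qquad(r>0),$$

where $q_h(r)$ is the fourth derivative at $\beta=0$ of

$$2\exp\{\beta rb_h(t)+\beta^2E_h(t,t)/2\}\,\Phi\{\beta\delta_h(t)\}.$$

If $b_h(t)\ne0$, then $q_h$ is a quartic with leading coefficient $b_h(t)^4$. If $b_h(t)=0$, then $q_h=3E_h(t,t)^2$, because $2\Phi-1$ is odd. For large $r$ every summand is therefore nonnegative, and it is positive unless $b_h(t)=E_h(t,t)=0$. This proves (a).

**Proof of (b).** Let $t\perp V$ and $u\in\mathcal N$. By (a), $b_h(t)=E_h(t,t)=0$. Taking $\partial=\partial_t^2$ in (D.4) gives

$$\sum_h\pi_h\kappa_h(r)e^{\alpha rb_h(u)}A_h(\alpha)=0,$$

where

$$A_h(\alpha)=e^{\alpha^2E_h(u,u)/2}\Big[\alpha^2E_h(t,u)^2\Phi\{\alpha\delta_h(u)\}+2\alpha E_h(t,u)\delta_h(t)\phi\{\alpha\delta_h(u)\}+\delta_h(t)^2\phi'\{\alpha\delta_h(u)\}\Big].$$

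Group the components by the triple $(\nu_h,a_h,b_h(u))$. By (LI), for $\alpha\ne0$ the sum of $\pi_hA_h(\alpha)$ over each group vanishes. But

$$A_h(\alpha)+A_h(-\alpha)=\alpha^2e^{\alpha^2E_h(u,u)/2}E_h(t,u)^2\ge0.$$

Hence every $E_h(t,u)$ is zero.

Since $u$ was an arbitrary member of the net, the projection of $E_ht$ on $V_1$ tends to zero. By (a), the compression of $E_h$ to $V_1^\perp$ tends to zero in spectral norm. The projection of $E_ht$ on $V_1^\perp$ therefore tends to zero as well. This proves (b).

**Proof of (c).** Suppose, after relabelling, that $\delta_1(t)\ne0$ along a sequence of $\theta$-regular mixtures. Put $F_l=E_l-\delta_l\delta_l^{\mathrm T}$.

We choose $u$ by the argument of Bang (1951). Let $v_l$ be the normalized nonzero projections of the vectors $b_l-b_1$ on $V_1$. Choose signs that maximize the length of $\sum_l\pm v_l$. Since changing one sign cannot increase the length, this sum has inner product at least 1 in absolute value with each $v_l$. Divide it by $g$ and take the nearest $u\in\mathcal N$. By (a),

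$$|u^{\mathrm T}(b_l-b_1)|\ge|b_l-b_1|/g-o(1)\quad\text{for all }l.\tag{D.5}$$

Next we choose $y\in\mathbb C^p$ so that, for a constant $C$ independent of $m$ and for all $l$:

1. $|y^{\mathrm T}E_ly|\le C$, and $|y^{\mathrm T}v|\le C|v|$ for $v\in\{b_l,\delta_l,E_lu,E_lt,b_l-b_1\}$;
2. $\sum|\langle T_k(\omega,\omega'u)[t],y^{\otimes(k-1)}\rangle|^2\le C/m$, summed over $\omega,\omega'\in\mathcal F_m$ and $1\le k\le2s$;
3. $|y^{\mathrm T}(F_l-F_1)y|\ge|F_l-F_1|/C$.

A standard complex normal vector has all three properties with positive probability when $C$ is large. It satisfies $E|\langle A,y^{\otimes k}\rangle|^2=k!|A|^2$ for every symmetric $A$. Properties 1 and 2 then follow from Markov's inequality, (D.3) and the size of $\mathcal F_m$.

For property 3, note that for real symmetric $A$ the variable $\operatorname{Re}(y^{\mathrm T}Ay)$ is a real Gaussian quadratic form with $L^2$ norm $|A|$. By Carbery and Wright (2001), such a form is at most $x|A|$ in absolute value with probability $O(x^{1/2})$.

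Pass to a further subsequence. By (a), (b) and property 1, $b_l(t)=E_l(t,u)=E_l(t,y)=0$. For $z=\alpha u+\beta y$, therefore,

$$\partial_t\Psi_\infty(r,z)=(2/\pi)^{1/2}\sum_l\pi_l\delta_l(t)\kappa_l(r)\exp\{rb_l(z)+F_l(z,z)/2\}.\tag{D.6}$$

By property 2 and (D.4), the Taylor coefficients of (D.6) in $\beta$ of orders $0,\dots,2s-2$ vanish for all $r>0$ and real $\alpha$.

Fix $\alpha\ne0$. The contribution of component $l$ to each coefficient is $\exp\{-r^2/(2a_l^2)+\alpha rb_l(u)\}$ times a linear combination of powers of $r$. By (LI), the coefficients still vanish when the sum is restricted to those $l$ with $a_l=a_1$ and $b_l(u)=b_1(u)$ in the limit.

For these $l$, (D.5) gives $|b_l-b_1|\to0$, and property 1 gives $b_l(y)=b_1(y)$. The common factor $\exp\{rb_1(z)\}$ can therefore be cancelled without changing the order of vanishing in $\beta$. By (LI) again, the sum can be restricted to those $l$ with $\nu_l=\nu_1$.

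Let $\mathcal I$ be the set of skewed components that remain. By regularity, it has at most $s$ members. Letting $\alpha\to0$, we obtain

$$\sum_{l\in\mathcal I}\pi_l\delta_l(t)F_l(y,y)^k=0,\qquad k=0,\dots,s-1.$$

By the Vandermonde determinant, the sum of $\pi_l\delta_l(t)$ over those $l\in\mathcal I$ with $F_l(y,y)=F_1(y,y)$ is zero. Since $\delta_1(t)\ne0$, some $l\ne1$ in $\mathcal I$ has $F_l(y,y)=F_1(y,y)$. Property 3 gives $|F_l-F_1|\to0$.

Apply $F_l-F_1$ to $t$ and use (b). This yields

$$\big|\delta_l(\delta_l^{\mathrm T}t)-\delta_1(\delta_1^{\mathrm T}t)\big|\to0.$$

Taking the inner product with $t$ shows that $\delta_l(t)=\pm\delta_1(t)\ne0$. Hence $|\delta_l\mp\delta_1|\to0$ and $|E_l-E_1|\to0$. The parameters $a$, $\nu$ and $b$ of the two components also approach each other. Thus $d(\vartheta_l,\vartheta_1)\to0$ or $d(\vartheta_l,\vartheta_1^-)\to0$, which contradicts regularity. This proves (c).

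### D.3 The subspace $\mathcal W$

Let $\Pi$ be the projection on $V^\perp$, and let $A=\Pi A\Pi$ be symmetric with $|A|=1$. In the expansion of $T_4(0,0)$ from (D.1), the terms containing $b_h$ contribute $O(|\Pi b_h|)$ to $\langle T_4(0,0),A\otimes A\rangle$. The remaining terms do not involve $\delta_h$, because $2\Phi-1$ is odd. Hence

$$\langle T_4(0,0),A\otimes A\rangle=\sum_h\pi_h\big\{\langle E_h,A\rangle^2+2\operatorname{tr}(E_hAE_hA)\big\}+O\big(\max_h|\Pi b_h|\big).$$

Since $|\operatorname{tr}(E_hAE_hA)|\le\|\Pi E_h\Pi\|^2$, (a) shows that the right side is $\sum_h\pi_h\langle E_h,A\rangle^2+o(1)$, uniformly as $m\to\infty$.

Consider the quadratic form $A\mapsto\langle\operatorname{Re}\hat T_4(0,0),A\otimes A\rangle$ on symmetric matrices with $A=\Pi A\Pi$. Let $\mathcal W_0$ be the span of its eigenvectors with eigenvalues at least $1/m$. Its dimension is at most $m^2|\hat T_4(0,0)|^2$. For unit $A$ in this space orthogonal to $\mathcal W_0$, the last display gives $w\langle E_h,A\rangle^2\le o(1)$. So the distance from $\Pi E_h\Pi$ to $\mathcal W_0$ tends to zero.

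Fix $m$ so that this distance is at most $\gamma/2$, and so that the assertions about $b_h$ and $\delta_h$ hold, by (a) and (c). Let $N_0\ge1$ bound $\dim V$. Repeat Section D.2 with a larger $m$. By (b), this gives a space $V'$ of bounded dimension with

$$|E_ht|\le\gamma/(4N_0^{1/2})\quad\text{for unit }t\perp V'.$$

Let $\Pi'$ be the projection on $(V+V')^\perp$. The matrix $E_h-\Pi E_h\Pi$ is the sum of a symmetric matrix with range in $V+V'$ and

$$(I-\Pi)E_h\Pi'+\Pi'E_h(I-\Pi).$$

The latter has Euclidean norm at most $2N_0^{1/2}\|E_h\Pi'\|\le\gamma/2$. Let $\mathcal W$ be the sum of $\mathcal W_0$ and the space of symmetric matrices with range in $V+V'$. It has bounded dimension, and every $E_h$ is within $\gamma$ of it. Finally, choose $\eta_2$ small enough for all the estimates in both runs to have the required accuracy with probability $0.9$. ∎
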